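\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\bgot}{\mathfrak{b}}
\newcommand{\ngot}{\mathfrak{n}}
\newcommand{\pgot}{\mathfrak{p}}
\newcommand{\qgot}{\mathfrak{q}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Horn}{\mathrm{Horn}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}

\title{Which $K$-types occur in the discrete series?}
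\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $K$-types of any discrete series representation of $\U(p,q)$ are exactly the integral points of an explicit convex polyhedron. When the Harish-Chandra and Blattner parameters lie in the same chamber, a $K$-type occurs if and only if its symplectic reduced space is non-empty, and it occurs once if and only if this space is a point. For $\Sp(2n,\R)$ and $\Orth(p,q)$, the criterion for occurrence holds up to a dilation by $2$, and this factor cannot be removed.
\end{abstract}

\maketitle

{\def\thefootnote{\relax}
\footnote{{\em Keywords}: discrete series, moment map, reduction, saturation, Horn inequalities.}
\addtocounter{footnote}{-1}}

{\small\tableofcontents}

\section{Introduction and statement of the results}

Blattner's formula, proved by Hecht and Schmid \cite{HS}, expresses the $K$-multiplicities of a discrete series representation as alternating sums. Paradan \cite{Pa03,Pa08} showed that these sums are Riemann--Roch numbers of reduced coadjoint orbits; see \cite{HSW,Pa19} for later extensions. It follows that the $K$-types lie in a Kirwan polyhedron, and that every rational point of the polyhedron gives a $K$-type after some dilation of the parameters. But the Riemann--Roch number of a non-empty space may vanish, so these results do not say which $K$-types occur in a given representation.

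Our aim is to answer this question for the unitary groups: see Theorems \ref{theo:A} and \ref{theo:B}. For the symplectic and orthogonal groups we show that the dilation can be chosen independently of the rank and of the parameters. This is Theorem \ref{theo:C}.

For compact groups these are the saturation theorems of Knutson--Tao \cite{KT}, Kapovich--Millson \cite{KM}, Belkale--Kumar \cite{BK} and Sam \cite{Sam} (see also \cite{OAI}), together with Fulton's conjecture \cite{KTW}. For the holomorphic discrete series the polyhedra were described by Deltour \cite{De}, and for $\U(p,q)$ saturation in this case follows from the theory of quivers \cite{DW,BVW}. For the other chambers there are algorithms \cite{BV} and generating functions \cite{WZ}, but we know of no earlier criterion for non-vanishing. The results just quoted do not apply to these chambers, for two reasons.
\begin{enumerate}
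\item The multiplicities are governed by quiver representations whose arrows are {\em constrained} by a flag. In \cite{DW,BVW} the flags and the arrows are independent.
\item For the symplectic and orthogonal groups these representations are also self-dual, and the flag need not be split by a non-degenerate subrepresentation.
\end{enumerate}

Our main tool is a dimension count modelled on Schofield's theory of general representations \cite{Sc}, as it was applied to saturation in \cite{DW,CBG,Be06}. The idea of repeating the count on a divisor comes from Belkale's proof of Fulton's conjecture \cite{Be07}. The idea of comparing isotropic and ordinary expected dimensions comes from \cite{BK}.

\subsection{The discrete series and their orbits}

Let $G$ be a connected linear reductive group with a compact Cartan subgroup $T$, and let $K\supset T$ be a maximal compact subgroup. Write $\mathfrak g_\C=\mathfrak k_\C\oplus\pgot$. We fix a system of positive roots, with nilpotent algebra $\ngot$ and half sums $\rho=\rho_c+\rho_n$. The discrete series representation with dominant Harish-Chandra parameter $\lambda$ is denoted $\pi_\Lambda$, where $\Lambda=\lambda-\rho_c+\rho_n$ is its Blattner parameter.

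Let $H\subset K$ be closed and connected. We write $V_\nu^H$ for its irreducible representation of highest weight $\nu$, and $\nu^*$ for the highest weight of the dual. Let $\Phi_H$ be the moment map of $H$ on the coadjoint orbit $\Ocal_\Lambda=G\cdot\Lambda$, and let $(\Ocal_\Lambda)_\nu=\Phi_H^{-1}(H\cdot\nu)/H$. The dominant elements in the image of $\Phi_K$ form the Kirwan polyhedron $\Delta_K(\Ocal_\Lambda)$. As in \cite{Pa08}, statements about $\Ocal_\Lambda$ require that
\begin{equation}\label{eq:chamber}
(\beta,\Lambda)>0\quad\text{for every positive non-compact root }\beta .
\end{equation}
Under this condition $\Phi_K$ is proper, and for every $k\geq1$ the weight $k\Lambda$ is again a Blattner parameter for the same positive system.

\subsection{Main results concerning the unitary groups}

Let $G=\U(p,q)$, $N=p+q$ and $\C^N=V_+\oplus V_-$. We order a basis $e_1,\dots,e_N$ of weight vectors so that $\ngot$ is upper triangular. The chamber is then recorded by the sequence of signs $\eps$ defined by $e_i\in V_{\eps_i}$.

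A {\em block subgroup} of $K$ is a product of unitary groups under which $V_+$ and $V_-$ are sums of standard representations of the factors, with repetitions allowed. Examples are $K$, $T$, and the diagonal $\U(p)$ in $\U(p,p)$.

\begin{theo}\label{theo:A}
Let $\pi_\Lambda$ be a discrete series representation of $\U(p,q)$ satisfying \eqref{eq:chamber}. Let $H$ be a block subgroup for which $\Phi_H$ is proper, for instance $H=K$. For every dominant weight $\nu$ of $H$:
\begin{itemize}
\item $V^H_\nu$ occurs in $\pi_\Lambda$ if and only if $(\Ocal_\Lambda)_\nu$ is non-empty;
\item it occurs exactly once if and only if $(\Ocal_\Lambda)_\nu$ is a point.
\end{itemize}
\end{theo}

For $q=0$ this contains the theorems of \cite{KT} and \cite{KTW}. The next result needs neither \eqref{eq:chamber} nor properness. In Section \ref{sec:horn} we attach to $\eps$, by an explicit recursion, a finite list $\Horn_\eps$ of pairs $(I,I')$ of subsets of $\{1,\dots,N\}$ with $|I|=|I'|$.

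\begin{theo}\label{theo:B}
$\bullet$ Let $\pi_\Lambda$ be any discrete series representation of $\U(p,q)$. Then $V^K_\mu$ occurs in $\pi_\Lambda$ if and only if
\begin{equation}\label{eq:horn}
\sum_{i}\Lambda_i=\sum_i\mu_i\quad\text{and}\quad
\sum_{i\in I}\Lambda_i+\sum_{i\in I'}\mu^*_i\leq0\quad\text{for all }(I,I')\in\Horn_\eps .
\end{equation}

$\bullet$ More generally, let $\pi$ be an irreducible tempered representation of $\U(p,q)$, or a module $A_\qgot(\lambda_0)$ with $\lambda_0$ dominant. For every block subgroup $H$, the $H$-types of $\pi$ are exactly the dominant weights lying in a convex rational polyhedron.
\end{theo}

\subsection{Main result concerning the symplectic and orthogonal groups}\label{sec:intro-C}

Let $G=\Sp(2n,\R)$ with $N=2n$, or $G=\SO_0(p,q)$ with $pq$ even and $N=p+q\geq3$. The Cartan involution again gives a decomposition $\C^N=V_+\oplus V_-$. The two summands are Lagrangian in the first case and mutually orthogonal in the second. We choose weight vectors $e_i\in V_{\eps_i}$ so that $\ngot$ is upper triangular and $\langle e_i,e_j\rangle\neq0$ only for $i+j=N+1$. When \eqref{eq:chamber} holds, we may also assume that $\Lambda_i\geq0$ for $i\leq N/2$.

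In the orthogonal case, the {\em conjugates} of a dominant weight $\mu$ of $K$ are the dominant weights conjugate to it under $\Orth(p)\times\Orth(q)$. They differ only by the sign of the last coordinate in each even-dimensional factor. In the symplectic case $\mu$ is its only conjugate.

We extend $\mu$ to $\tilde\mu\in\Z^N$ by the rule $\tilde\mu_{N+1-i}=-\tilde\mu_i$. In the orthogonal case we first replace $\mu$ by its conjugate with non-negative coordinates. Then $\tilde\mu$ is dominant for $\U(V_+)\times\U(V_-)$.

\begin{theo}\label{theo:C}
Let $\pi_\Lambda$ be a discrete series representation of $\Sp(2n,\R)$ or $\SO_0(p,q)$ satisfying \eqref{eq:chamber}, and let $\mu$ be a dominant weight of $K$. The following statements are equivalent.
\begin{enumerate}
\item Some conjugate of $\mu$ belongs to $\Delta_K(\Ocal_\Lambda)$.
\item For some conjugate $\mu'$ of $\mu$, the representation $V^K_{2\mu'}$ occurs in $\pi_{2\Lambda}$.
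\item The pair $(\tilde\Lambda,\tilde\mu)$ satisfies \eqref{eq:horn}.
\end{enumerate}
Moreover, $\mu$ itself belongs to $\Delta_K(\Ocal_\Lambda)$ if and only if $V^K_{6\mu}$ occurs in $\pi_{6\Lambda}$.
\end{theo}

The factor $2$ is necessary (Section \ref{sec:examples}). We do not know whether $6$ can be lowered to $2$ in the last assertion. We prove nothing for $\Sp(p,q)$, $\SO^*(2n)$ or the exceptional groups. For the first two families, the trace used in Lemma \ref{lem:selfdual} has the wrong sign.

\section{Quantization commutes with reduction}

\subsection{Multiplicities along a ray}

We use the following form of Paradan's theorem.

\begin{prop}[\cite{Pa08}]\label{prop:QR}
Suppose that \eqref{eq:chamber} holds and that $\Phi_H$ is proper. Let $m_k$ be the multiplicity of $V^H_{k\nu}$ in $\pi_{k\Lambda}$. If $(\Ocal_\Lambda)_\nu$ is empty, then $m_k=0$ for all $k$. Otherwise this space is connected, of some dimension $2s$, and $m_k\sim ak^s$ with $a>0$ as $k$ runs through the multiples of some integer.
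\end{prop}

Indeed, $m_k$ is the quantization of $(\Ocal_{k\Lambda})_{k\nu}$ by \cite[Theorem 1.9]{Pa08}; a compact centre makes no difference there. The estimate follows from the Riemann--Roch formula on the partial desingularization of \cite{MS}, as in the proof of \cite[Lemma 2.5]{Pa08}. Connectedness is proved in \cite{LMTW}.

\subsection{Multiplicities as spaces of functions}

Let $B_K$ be the Borel subgroup of $K_\C$ given by the positive roots. For a $B_K$-stable subspace $X_0\subset\pgot$, let $\Lcal_\Lambda$ be the line bundle on $K_\C\times_{B_K}X_0$ with fibre $\C_{-\Lambda}$.

\begin{prop}\label{prop:H0}
Let $\pi$ be a discrete series representation, or a non-zero limit of discrete series of $\U(p,q)$, and put $X_0=\ngot\cap\pgot$. Alternatively, let $\pi=A_\qgot(\lambda_0)$ with $\lambda_0$ dominant, and let $X_0$ be the intersection of $\pgot$ with the nilradical of $\qgot$. Let $\Lambda$ be the lowest $K$-type of $\pi$. Then the $K$-finite dual of $\pi$ is $H^0(K_\C\times_{B_K}X_0,\Lcal_\Lambda)$.
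\end{prop}

This is essentially known, and a proof is given in Appendix A.

Every irreducible tempered representation of $\U(p,q)$ is induced from a discrete series, or a limit of discrete series, of a group $\U(1)^r\times\U(p-r,q-r)$ \cite{KZ}. Its restriction to $K$ is therefore induced from a block subgroup $K_1$, and the inducing module has the form given in Proposition \ref{prop:H0}. In the other cases we put $K_1=K$.

In all cases, the $K$-finite dual of $\pi$ consists of the regular functions on $X_0\times K_\C$ such that $f(b\cdot x,yb^{-1})=\Lambda(b)^{-1}f(x,y)$ for $b\in B_{K_1}$. The group $K$ acts on them by left translation in $y$. Taking highest weight vectors for $H$, we find that the multiplicity of $V_\nu^H$ in $\pi$ is the dimension of the space of regular functions on $X_0\times K_\C$ satisfying
\begin{equation}\label{eq:functions}
f(b\cdot x,\,b'yb^{-1})=\Lambda(b)^{-1}\nu^*(b')^{-1}f(x,y),\qquad b\in B_{K_1},\ b'\in B_H .
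\end{equation}

\subsection{Outline of the proofs}

For $\U(p,q)$, the pair $(x,y)$ is a representation of a quiver by matrices of staircase shape. In Section \ref{sec:stair} we construct functions satisfying \eqref{eq:functions} as determinants, and we compute the generic corank of the underlying matrix. Section \ref{sec:horn} converts the answer into inequalities. In Section \ref{sec:proofs} we deduce Theorems \ref{theo:A} and \ref{theo:B}. We then obtain Theorem \ref{theo:C} by showing that the determinants survive restriction to self-dual representations.

\section{Semi-invariants of staircase spaces}\label{sec:stair}

\subsection{Staircase spaces}

Consider a finite quiver, possibly with oriented cycles. At each vertex $v$ we take a vector space $V_v$ with a basis $(e_i)$ indexed by a totally ordered set $A_v$. Put $A=\coprod A_v$ and $V=\bigoplus V_v$. For $i\in A_v$, let $F_i\subset V_v$ be the span of the $e_j$ with $j\leq i$. Let $B=\prod B_v$ be the stabilizer of these flags, with Lie algebra $\bgot=\bigoplus\bgot_v$. All subspaces of $V$ are understood to be graded by the vertices.

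\begin{defi}
A {\em staircase space} is a sum $X=\bigoplus_{a:v\to w}X_a$ over the arrows, where each $X_a\subset\Hom(V_v,V_w)$ is a subspace with $\bgot_wX_a\bgot_v\subset X_a$.
\end{defi}

The space $X$ is spanned by matrix units, and $B$ acts on it by conjugation. For $I\subset A$ we always write $J=A\setminus I$. Let $V_I$ be the span of the $e_i$ with $i\in I$, and let $X_I$ be the staircase space on $V_I$ obtained by deleting the other rows and columns. We write $\bgot(I,J)$ and $X(I,J)$ for the blocks mapping $V_I$ to $V_J$.

A subspace has {\em position} $I$ if it lies in the Schubert cell $B\cdot V_I$. The pairs $(x,S)$, where $S$ is a subrepresentation of $x\in X$ in position $I$, form a vector bundle $E_I$ over this cell, and
$$
\dim E_I=\dim X+\chi(I),\qquad\text{where }\chi(I):=\dim\bgot(I,J)-\dim X(I,J).
$$

For $x'\in X_I$ and $x''\in X_J$, let $\Hom(x',x'')$ be the kernel of the map $g\mapsto x''g-gx'$ from $\bgot(I,J)$ to $X(I,J)$. Let $d(I)$ be its generic dimension, so that $d(I)\geq\chi(I)$. If $x$ preserves $V_I$ and has diagonal blocks $x',x''$, then $\Hom(x',x'')$ is the tangent space at $V_I$ to the fibre of $E_I\to X$. In particular,
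\begin{equation}\label{eq:dominant}
\chi(I)=d(I)=0\quad\Longrightarrow\quad E_I\to X\text{ is dominant}.
\end{equation}

A weight $\theta\in\mathbb Q^A$ is {\em dominant} if it is non-increasing on each $A_v$. Put $\theta(I)=\sum_{i\in I}\theta_i$, and $\theta(S)=\theta(I)$ if $S$ has position $I$. Then
\begin{equation}\label{eq:theta}
\theta(S)=\sum_{i\in A}(\theta_i-\theta_{i^+})\dim(S\cap F_i),
\end{equation}
where $i^+$ is the successor of $i$, and $\theta_{i^+}=0$ if $i$ is maximal. For dominant $\theta$, this formula shows that $\theta(S)$ is upper semicontinuous on each Grassmannian, and that $\theta(S\cap S')+\theta(S+S')\geq\theta(S)+\theta(S')$. Hence
$$
\delta(x):=\max\{\theta(S)\mid S\text{ a subrepresentation of }x\}\ \geq0
$$
is upper semicontinuous in $x$, and the maximum is attained by a unique smallest subrepresentation $S(x)$. For an irreducible subvariety $Z\subset X$, we denote by $\delta(Z)$ the minimum of $\delta$ on $Z$, which is also its generic value.

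For integral $\theta$, let $\SI_\theta$ be the space of polynomials on $X$ such that $f(b\cdot x)=\theta(b)^{-1}f(x)$ for all $b\in B$.

\begin{lem}\label{lem:basic}
Let $\theta$ be dominant.
\begin{enumerate}
\item If $f\in\SI_\theta$ and $f(x)\neq0$, then $\theta(A)=0$ and $\delta(x)=0$.
\item If $x$ has a subrepresentation in position $I$, then $\delta(x)\geq\theta(I)+\delta(X_J)$.
\item Suppose that $\theta<\theta(I)$ on the proper subrepresentations of $x'\in X_I$, and that $\theta\leq0$ on the subrepresentations of $x''\in X_J$. Then $\Hom(x',x'')=0$. In particular, $d(I)=0$ if $I$ is the position of some $S(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Using the action of $B$, we may assume that a given subrepresentation is $V_I$.

(1) Scalars act trivially on $X$, so $\theta(A)=0$. Let $\tau(t)$ act by $t$ on $V_I$ and by $1$ on $V_J$. Then $\tau(t)\cdot x$ has a limit as $t\to0$, and $f(\tau(t)\cdot x)=t^{-\theta(I)}f(x)$. Hence $\theta(I)\leq0$.

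(2) The preimage of a subrepresentation of $V/V_I$ in position $J'\subset J$ has position $I\cup J'$.

(3) Let $g\neq0$ be in $\Hom(x',x'')$. Since $g$ respects the flags, \eqref{eq:theta} gives $\theta(\mathrm{im}\,g)\geq\theta(I)-\theta(\ker g)>0$, a contradiction.
\end{proof}

\subsection{The determinants}

Let $\theta$ be dominant and integral. Choose an integer $c\geq1$ such that $\theta_i+c\geq0$ for all $i$. By dominance, there is a finite family $(i(r))_r$ of elements of $A$ such that, for each $i\in A_v$, exactly $\theta_i+c$ of its members lie in $A_v$ and are $\geq i$. For a subspace $S$ we put $\Ucal(S)=\bigoplus_r(S\cap F_{i(r)})$. Then
\begin{equation}\label{eq:index}
\dim\Ucal(S)-\dim S^{\oplus c}=\theta(S).
\end{equation}

Let $\Pcal$ be the vector space of families $P=(P_{sr})$, where $1\leq s\leq c$ and $P_{sr}$ is a formal linear combination of paths of length $<|A|$ starting at the vertex of $i(r)$. We define
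$$
M(P,x):\Ucal(V)\longrightarrow V^{\oplus c},\qquad (u_r)\longmapsto\Big(\sum_rP_{sr}(x)u_r\Big)_s .
$$
We have $M(P,b\cdot x)=b\,M(P,x)\,b^{-1}$. Therefore $\det M(P,\cdot)$ belongs to $\SI_\theta$ when $\theta(A)=0$.

For an irreducible subvariety $Z\subset X$, let $\kappa(Z)$ be the generic dimension of $\ker M(P,x)$ on $\Pcal\times Z$. If $S$ is a subrepresentation, $M(P,x)$ maps $\Ucal(S)$ to $S^{\oplus c}$. So \eqref{eq:index} gives $\kappa(Z)\geq\delta(Z)$. We define $\kappa(X_J)$ in the same way, using the same space $\Pcal$ and the maps $\Ucal(V_J)\to V_J^{\oplus c}$.

\subsection{Computation of $\kappa$}

Let $D_I(Z)$ be the dimension of the fibre of $E_I\to X$ over a generic point of $Z$.

\begin{lem}\label{lem:key}
Suppose that $\kappa(Z)>0$. Then there is a position $I\neq\emptyset$, realized by a subrepresentation of the generic point of $Z$, such that
$$
\kappa(Z)\leq\theta(I)+D_I(Z)\qquad\text{and}\qquad d(I)\leq\kappa(X_J).
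$$
\end{lem}

\begin{proof}
After shrinking $Z$, we may assume that for each $I$ the fibres of $E_I$ over $Z$ are all empty or all of dimension $D_I(Z)$. Consider the triples $(P,x,u)$, where $(P,x)\in\Pcal\times Z$ has kernel of dimension $\kappa(Z)$ and $u\neq0$ lies in this kernel. They form an irreducible variety of dimension $\dim\Pcal+\dim Z+\kappa(Z)$. Let $S$ be the subrepresentation generated by the components $u_r$. On a dense constructible set of triples, $S$ has a fixed position $I\neq\emptyset$.

We count these triples in another way. The pair $(x,S)$ depends on at most $\dim Z+D_I(Z)$ parameters, and $u$ lies in $\Ucal(S)$. Since the $u_r$ generate $S$, the linear map $P\mapsto M(P,x)u$ from $\Pcal$ to $S^{\oplus c}$ is onto. So $P$ lies in a subspace of codimension $\dim S^{\oplus c}$. With \eqref{eq:index}, this gives the first inequality.

The chosen triples project onto a dense subset of $\Pcal$. Translating by $B$, we see that for generic $P$ there exist $x'\in X_I$ and $u\in\Ucal(V_I)$ such that $u$ generates $V_I$ and $M(P,x')u=0$. Now let $x''\in X_J$ be arbitrary. If $g\in\Hom(x',x'')$, then $(gu_r)_r$ belongs to $\Ucal(V_J)$ and is killed by $M(P,x'')$. The map $g\mapsto(gu_r)_r$ is injective, because $u$ generates $V_I$. Hence $\dim\ker M(P,x'')\geq d(I)$, which is the second inequality.
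\end{proof}

\begin{prop}\label{prop:kappa}
If $Z$ is $X$ or an irreducible hypersurface of $X$, then $\kappa(Z)=\delta(Z)$.
\end{prop}

\begin{proof}
We argue by induction on $A$. We may assume that $\kappa(Z)>0$. Take $I$ as in Lemma \ref{lem:key}.

We claim that $D_I(Z)\leq d(I)$. Suppose first that $E_I$ is mapped into $Z$. Then the generic fibre has dimension at most that of its tangent space at a generic point of $E_I$, and this is $d(I)$. Otherwise $Z$ is a hypersurface, and its preimage in the irreducible variety $E_I$ has dimension at most $\dim E_I-1=\dim Z+\chi(I)$. Then $D_I(Z)\leq\chi(I)\leq d(I)$.

The induction hypothesis and Lemma \ref{lem:basic}(2) now give
$$
\kappa(Z)\leq\theta(I)+\kappa(X_J)=\theta(I)+\delta(X_J)\leq\delta(Z).\qedhere
$$
\end{proof}

\begin{theo}\label{theo:stair}
Let $X$ be a staircase space and let $\theta$ be a dominant integral weight.
\begin{itemize}
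\item $\SI_\theta\neq0$ if and only if $\theta(A)=0$ and $\delta(X)=0$.
\item If $\dim\SI_\theta=1$, then $\dim\SI_{k\theta}=1$ for all $k\geq1$.
\end{itemize}
\end{theo}

\begin{proof}
The conditions in the first point are necessary by Lemma \ref{lem:basic}(1). If they hold, then $\kappa(X)=0$, so some $\det M(P,\cdot)$ is non-zero.

Suppose now that $f$ spans $\SI_\theta$. If $f$ is constant, then $\theta=0$ and there is nothing to prove. Otherwise let $Z_1,\dots,Z_l$ be the irreducible components of $\{f=0\}$. Every $\det M(P,\cdot)$ is a multiple of $f$, so $\delta(Z_j)=\kappa(Z_j)>0$. By Lemma \ref{lem:basic}(1), every element of $\SI_{k\theta}$ with $k\geq1$ vanishes on all the $Z_j$.

Let $0\neq g\in\SI_{k\theta}$, and put $a=\min_j\mathrm{ord}_{Z_j}(g)/\mathrm{ord}_{Z_j}(f)$. Choose $m\geq1$ such that $ma$ is an integer. The polynomial $g^m/f^{ma}$ lies in $\SI_{m(k-a)\theta}$, and it does not vanish on at least one $Z_j$. Hence $a\geq k$, that is, $f^k$ divides $g$. Then $g/f^{k-1}\in\SI_\theta=\C f$, so $g\in\C f^k$.
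\end{proof}

\section{Description of the polyhedron}\label{sec:horn}

We now compute $\delta(X)$ by a Harder--Narasimhan recursion, in the spirit of \cite{Re}. It is applied to all the spaces $X_I$.

\begin{defi}
The set $\Horn(A)$ of subsets of $A$ is defined by induction. It contains $\emptyset$ and $A$. Any other subset $I$ belongs to it if and only if $\chi(I)=0$ and there is a dominant $\eta\in\mathbb Q^A$ such that
$$
\eta(I_1)<\eta(I)\ \text{ for all }I_1\in\Horn(I)\setminus\{I\},\qquad
\eta(J_1)\leq0\ \text{ for all }J_1\in\Horn(J).
$$
\end{defi}

Here $\chi(I)$ is a count of matrix entries, and the existence of $\eta$ is a problem of linear programming.

\begin{prop}\label{prop:horn}
\begin{enumerate}
\item If $I\in\Horn(A)$, then $E_I\to X$ is dominant.
\item For dominant $\theta$ and generic $x$, the position of $S(x)$ belongs to $\Horn(A)$.
\end{enumerate}
Consequently $\delta(X)=\max\{\theta(I)\mid I\in\Horn(A)\}$.
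\end{prop}

\begin{proof}
We prove both points by induction on $A$. The cases $I=\emptyset$ and $I=A$ are trivial.

(1) Use the weight $\eta$ of the definition, and take $x'\in X_I$ and $x''\in X_J$ generic. By (2) for $I$, the position of $S(x')$ is an element of $\Horn(I)$ of weight at least $\eta(I)$. So $S(x')=V_I$. By (2) for $J$, all subrepresentations of $x''$ have weight $\leq0$. Lemma \ref{lem:basic}(3) gives $d(I)=0$, and we conclude with \eqref{eq:dominant}.

(2) Let $I$ be the position of $S(x)$ for generic $x$. Any subrepresentation of such an $x$ in position $I$ has the same weight and dimension as $S(x)$, so it equals $S(x)$. Hence $\chi(I)=0$, and the pairs $(x,S(x))$ contain a dense open $B$-stable subset of $E_I$. The fibre of $E_I$ over $V_I$ maps onto $X_I\times X_J$. So we can choose $x$ with $S(x)=V_I$ and with generic diagonal blocks. By (1) for $I$ and for $J$, the weight $\eta=\theta$ satisfies the required inequalities.
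\end{proof}

\section{Multiplicities of the discrete series}\label{sec:proofs}

\subsection{Proof of Theorems \ref{theo:A} and \ref{theo:B}}\label{sec:unitary}

Let $G=\U(p,q)$. We take one vertex for each factor of $K_1$ and one for each factor of $H$. The space $X_0$ is a staircase space on the first set of vertices. As a $K_1\times H$-module, $\End(V_+)\times\End(V_-)$ is a sum of full spaces of arrows from the first set to the second. Thus
$$
X=X_0\times\End(V_+)\times\End(V_-)
$$
is a staircase space, with $B=B_{K_1}\times B_H$. The function $(x,y)\mapsto\det y$ belongs to $\SI_{\theta_0}$ for a weight $\theta_0$ which is constant on each $A_v$. By Lemma \ref{lem:basic}(1) and Proposition \ref{prop:horn}, $\theta_0(A)=0$ and $\theta_0\leq0$ on $\Horn(A)$.

The weight $\theta=(\Lambda,\nu^*)$ is dominant. The regular functions on $X_0\times K_\C$ are obtained from $\C[X]$ by inverting $\det y$. So \eqref{eq:functions} shows that the multiplicity of $V_\nu^H$ is the increasing limit
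$$
m(\Lambda,\nu)=\lim_{t\to\infty}\dim\SI_{\theta+t\theta_0}.
$$
By Theorem \ref{theo:stair} and Proposition \ref{prop:horn}, it is non-zero if and only if
\begin{equation}\label{eq:general}
\theta(A)=0\quad\text{and}\quad\theta(I)\leq0\ \text{ for all }I\in\Horn(A)\text{ with }\theta_0(I)=0 .
\end{equation}
This proves the second point of Theorem \ref{theo:B}.

For a discrete series and $H=K$, the set $A$ consists of two copies of $\{1,\dots,N\}$, and $X_0$ is spanned by the matrix units $E_{ij}$ with $i<j$ and $\eps_i\neq\eps_j$. A subset of $A$ is a pair $(I,I')$, on which $\theta_0$ takes the value $|I|-|I'|$. We define $\Horn_\eps$ as the set of $(I,I')\in\Horn(A)$ with $|I|=|I'|$. Then \eqref{eq:general} is \eqref{eq:horn}, and Theorem \ref{theo:B} is proved.

We turn to Theorem \ref{theo:A}. The conditions \eqref{eq:general} are homogeneous in $(\Lambda,\nu)$. So $m_1\neq0$ as soon as some $m_k\neq0$, and the first point follows from Proposition \ref{prop:QR}.

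If $m_1=1$, then $\dim\SI_{\theta+t\theta_0}=1$ for all large $t$. By Theorem \ref{theo:stair}, $m_k=1$ for all $k$. Proposition \ref{prop:QR} then shows that the reduced space is a point. Conversely, if it is a point, then $m_1\geq1$, and $m_k$ is bounded along the multiples of some integer. Two independent solutions $f,g$ of \eqref{eq:functions} would give $k+1$ independent solutions $f^jg^{k-j}$ at level $k$. Hence $m_1=1$. \qed

\subsection{Proof of Theorem \ref{theo:C}}

We use the notation of Section \ref{sec:intro-C}. Let $X$ be the staircase space just attached to $\U(V_+,V_-)$, to the signs $\eps$, and to the subgroup $\U(V_+)\times\U(V_-)$. We write $\xi^\dagger$ for the adjoint of $\xi\in\End(\C^N)$. The elements of $X_0$ with $x^\dagger=-x$ form the space $\ngot\cap\pgot$ of $G$.

Let $\tilde K$ be the group of complex isometries preserving $V_+$ and $V_-$. It is $\mathrm{GL}_n$ or $\Orth_p\times\Orth_q$, and its identity component is $K_\C$. For each component $\gamma K_\C$ of $\tilde K$ we put
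$$
Z_\gamma=(\ngot\cap\pgot)\times\gamma K_\C .
$$
This is a smooth, closed, irreducible subvariety of $X$.

We also define an integer $e(\gamma)$. In the symplectic case, $e(\gamma)=0$. In the orthogonal case, let $L_\pm\subset V_\pm$ be the maximal isotropic member of the standard flag, and let $e(\gamma)$ be the generic value of $\sum_\pm\dim(L_\pm\cap y^{-1}L_\pm)$ for $y\in\gamma K_\C$. Each term is $0$ in odd dimension. In even dimension it is $0$ on one component of the orthogonal group and $1$ on the other. So $e(\gamma)\leq2$, and $e(\gamma_0)=0$ for some $\gamma_0$.

Let $\theta=(\tilde\Lambda,\tilde\mu^*)+t\theta_0$, where $t$ is a large integer. This weight is dominant, and $\theta(A)=0$. Its restriction to $B_K\times B_K$ is $2(\Lambda,\nu)$, where $\nu$ is a conjugate of $\mu^*$. Choose each $\gamma$ so that it normalizes $T$ and $B_K$. By \eqref{eq:functions}, applied to $f(x,\gamma y)$, we have the following.
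\begin{quote}
$(*)$ The functions of weight $k(\Lambda,\nu)$ on $Z_\gamma$ compute the multiplicity of $V^K_{k\mu_\gamma}$ in $\pi_{k\Lambda}$, where $\mu_\gamma$ is a conjugate of $\mu$. Every conjugate arises from some $\gamma$.
\end{quote}

A subrepresentation of $z=(x,y)\in Z_\gamma$ is a pair $S=(S_1,S_2)$ with $xS_1\subset S_1$ and $yS_1\subset S_2$. We call it {\em balanced} if $S_2=yS_1$, that is, if $\theta_0(S)=0$. In that case $S^\perp=(S_1^\perp,S_2^\perp)$ is also a balanced subrepresentation, and $\theta(S^\perp)=\theta(S)$. Otherwise $\theta_0(S)<0$. We take $t$ so large that
\begin{equation}\label{eq:large}
\theta(S)<-\dim\bgot\quad\text{for every unbalanced }S .
\end{equation}

From here on, $I$ again denotes a subset of $A$. The heart of the proof is the following estimate.

\begin{lem}\label{lem:selfdual}
If $I$ is the position of a balanced subrepresentation of the generic point of $Z_\gamma$, then $D_I(Z_\gamma)\leq\chi(I)+e(\gamma)$.
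\end{lem}

\begin{proof}
The group $B$ has finitely many orbits on pairs of subspaces (Appendix B). So there is a smooth irreducible variety $\Sigma\subset E_I$, dominating $Z_\gamma$ and of dimension $\dim Z_\gamma+D_I(Z_\gamma)$, on which $(S,S^\perp)$ stays in one $B$-orbit. Fix a generic point $(z,S)$ of $\Sigma$, with $z=(x,y)$.

Consider the two-term complex
$$
C^0=\bgot\ \xrightarrow{\ \partial\ }\ C^1=X,\qquad \partial(\xi_1,\xi_2)=([\xi_1,x],\ \xi_2y-y\xi_1).
$$
It carries an involution $\sigma$, given by $\xi_j\mapsto-\xi_j^\dagger$, $\dot x\mapsto-\dot x^\dagger$ and $\dot y\mapsto-y\dot y^\dagger y$. We denote the eigenspaces by the subscripts $\pm$, so that $C^1_+=T_zZ_\gamma$. Let $C_S$ be the subcomplex of elements preserving $S$. Then $\sigma C_S=C_{S^\perp}$. Writing $\chi$ for the Euler characteristic, we have $\chi(C/C_S)=\chi(I)$. Put
$$
\bar C=C_+/(C_+\cap C_S),\qquad Q=C/(C_S+C_{S^\perp}).
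$$

{\em Step 1.} Let $(\dot z,\dot S)$ be tangent to $\Sigma$. The variation of $(S,S^\perp)$ is induced by some $\xi\in\bgot$. It is then also induced by $\sigma\xi$, so we may take $\xi\in C^0_+$. Since $S$ remains a subrepresentation, $\dot z-\partial\xi\in C^1_+\cap C^1_S$. Counting the pairs $(\dot z,\dot S)$ that satisfy these conditions, we obtain $D_I(Z_\gamma)\leq\chi(\bar C)$.

By generic smoothness every $\dot z\in C^1_+$ occurs. So $\partial$ is onto in $\bar C$, hence also in its quotient $Q_+$. In particular $\chi(Q_+)\geq0$. Finally, the sequence $0\to\bar C\to C/C_S\to Q_-\to0$ is exact. Therefore
$$
\chi(I)\geq D_I(Z_\gamma)+\chi(Q_-)\geq D_I(Z_\gamma)-\ell,
$$
where $\ell=\chi(Q_+)-\chi(Q_-)=\Tr(\sigma|Q^0)-\Tr(\sigma|Q^1)$. It remains to prove that $\ell\leq e(\gamma)$.

{\em Step 2: the symplectic case.} The involution exchanges the components of $\xi_1$, $\xi_2$ and $\dot y$ attached to $V_+$ and to $V_-$. These components contribute $0$ to $\ell$.

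Each component $\dot x:V_\pm\to V_\mp$ defines a bilinear form $\langle\dot xv,w\rangle$ on $V_\pm$. These forms make up a symmetric staircase in the sense of Appendix B, on which $\sigma$ acts by transposition. The component preserves $S_1$ if and only if the form vanishes on $(S_1\cap V_\pm)\times(S_1^\perp\cap V_\pm)$. By Lemma \ref{lem:trace}, the corresponding trace on $Q^1$ is non-negative. Hence $\ell\leq0$.

{\em Step 3: the orthogonal case.} Now $\sigma$ exchanges the two components of $\dot x$, which therefore contribute $0$. On each $V_\pm$ we identify $\xi_1$, $\xi_2$ and $\dot y$ with the forms
$$
\langle\xi_1v,w\rangle,\qquad\langle\xi_2yv,yw\rangle,\qquad\langle\dot yv,yw\rangle .
$$
Then $\sigma$ acts as minus the transposition. The first family of forms is a symmetric staircase for the standard flag, and the second is one for the image of this flag under $y^{-1}$. The third consists of all forms.

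Let $R_\pm=S_1\cap S_1^\perp\cap V_\pm$. By Lemma \ref{lem:trace}, the contribution of $V_\pm$ to $\ell$ is at most
$$
-\big(\dim R_\pm-\dim(R_\pm\cap L_\pm)\big)-\big(\dim R_\pm-\dim(R_\pm\cap y^{-1}L_\pm)\big)+\dim R_\pm .
$$
This is at most $\dim(L_\pm\cap y^{-1}L_\pm)$. Hence $\ell\leq e(\gamma)$.
\end{proof}

\begin{prop}\label{prop:selfdual}
\begin{enumerate}
\item If $\mu_\gamma\in\Delta_K(\Ocal_\Lambda)$, then $\delta(Z_\gamma)=0$.
\item $\kappa(Z_\gamma)\leq\delta(Z_\gamma)+e(\gamma)$.
\item If $e(\gamma)=0$, then $\delta(Z_\gamma)=\delta(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Proposition \ref{prop:QR} and $(*)$, there are $k\geq1$, a function $f$ of weight $k(\Lambda,\nu)$ on $Z_\gamma$, and a point $z$ with $f(z)\neq0$. The subrepresentation $S=S(z)$ is balanced by \eqref{eq:large}. As $S^\perp$ also has maximal weight, $S\subset S^\perp$.

By the Bruhat decomposition, after translating by $B_K\times B_K$ we may assume that $S=V_I$ is an isotropic coordinate subspace. Let $\tau(s)\in T_\C\times T_\C$ act by $s$ on $V_I$, by $s^{-1}$ on the dual coordinate subspace, and by $1$ on the remaining basis vectors. Since $z$ preserves $S$ and $S^\perp$, the point $\tau(s)\cdot z$ has a limit as $s\to0$, and this limit lies in $Z_\gamma$. Now $f(\tau(s)\cdot z)=s^{-k\theta(I)}f(z)$, so $\delta(z)=\theta(I)\leq0$.

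(2) Suppose that $\kappa(Z_\gamma)>0$, and take $I$ as in Lemma \ref{lem:key}. The first inequality of that lemma and \eqref{eq:large} show that $I$ is balanced. Lemma \ref{lem:selfdual} gives $D_I(Z_\gamma)\leq d(I)+e(\gamma)$. By Proposition \ref{prop:kappa} and Lemma \ref{lem:basic}(2),
$$
\kappa(Z_\gamma)\leq\theta(I)+\delta(X_J)+e(\gamma)\leq\delta(Z_\gamma)+e(\gamma).
$$

(3) Let $I$ be the position of $S(z)$ for generic $z\in Z_\gamma$. It is balanced. We have $\chi(I)\geq0$ by Lemma \ref{lem:selfdual}, and $d(I)=0$ by Lemma \ref{lem:basic}(3). So $\chi(I)=0$, and \eqref{eq:dominant} gives $\delta(X)\geq\theta(I)=\delta(Z_\gamma)$. The opposite inequality is clear.
\end{proof}

We can now prove Theorem \ref{theo:C}. By Section \ref{sec:unitary}, statement (3) of the theorem means that $\delta(X)=0$ for large $t$. So (1) implies (3), by Proposition \ref{prop:selfdual}(1). If (3) holds, then $\kappa(Z_{\gamma_0})=0$. Some $\det M(P,\cdot)$ then restricts to a non-zero function of weight $2(\Lambda,\nu)$ on $Z_{\gamma_0}$, and $(*)$ gives (2). That (2) implies (1) follows from Proposition \ref{prop:QR}, as does the ``if'' part of the last assertion.

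For the ``only if'' part, suppose that $\mu=\mu_\gamma$ lies in $\Delta_K(\Ocal_\Lambda)$. Replace $\theta$ by $3\theta$, the integer $c$ by $3c$, and the family $(i(r))$ by three copies of itself. For each $z$, this replaces the linear space of matrices $\{M(P,z)\}_P$ by its tensor product with the space of $3\times3$ matrices. The regularity lemma of \cite{IQS} states that the maximal rank in the tensor product of a space of matrices with the $d\times d$ matrices is divisible by $d$. So $\kappa(Z_\gamma)$ is now divisible by $3$. It is at most $2$ by Proposition \ref{prop:selfdual}, hence it vanishes. We obtain a non-zero function of weight $6(\Lambda,\nu)$ on $Z_\gamma$. \qed

\subsection{Examples}\label{sec:examples}

\subsubsection{The case of $\U(2,1)$}
Take $\eps=(+,-,+)$. A generic $x$ sends $e_3$ to a multiple of $e_2$, and $e_2$ to a multiple of $e_1$. Its non-zero proper subrepresentations are $\C e_1$ and $\C e_1+\C e_2$. Hence the $K$-types are the $\mu$ with
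$$
\textstyle\sum\mu_i=\sum\Lambda_i,\qquad\mu_1\geq\Lambda_1,\qquad\mu_1+\mu_2\geq\Lambda_1+\Lambda_2 .
$$

\subsubsection{The cases of $\Sp(4,\R)$ and $\SO_0(3,2)$}
Take the holomorphic discrete series of $\Sp(4,\R)$ with $\Lambda=(a,a)$. Its $K$-types are the $(a+2j,a+2l)$ with $j\geq l\geq0$. The weight $(a+1,a+1)$ belongs to $\Delta_K(\Ocal_\Lambda)$ and differs from $\Lambda$ by a root, but it does not occur. For even $a$ the example descends to $\SO_0(3,2)$. So the factor $2$ in Theorem \ref{theo:C} cannot be removed in either family.

\section{Appendices}

\subsection{Appendix A}

We prove Proposition \ref{prop:H0}. Put $Y=K_\C\times_{B_K}X_0$. By Bott's theorem, Blattner's formula states that the dual of $\pi|_K$ is $\sum(-1)^iH^i(Y,\Lcal_\Lambda)$; see \cite{HS}, and \cite[Chapters V and XI]{KV} for the modules $A_\qgot(\lambda_0)$ and the limits. So we must show that the higher cohomology vanishes.

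The variety $Y$ is smooth, and it is closed in $K_\C/B_K\times\pgot$. If $\eta$ is strictly dominant for $K$, then $\Lcal_\eta$ is ample relative to the projective morphism $Y\to\pgot$. Let $2\rho(X_0)$ be the sum of the weights of $X_0$. The canonical bundle of $Y$ is $\omega_Y=\Lcal_{2\rho(X_0)-2\rho_c}$. In all cases $\Lambda=\lambda_0+2\rho(X_0)$, where $\lambda_0=\lambda-\rho$ for the discrete series and their limits. Thus $\Lcal_\Lambda\otimes\omega_Y^{-1}=\Lcal_{\lambda_0+2\rho_c}$. When $\lambda_0$ is dominant, the relative Kawamata--Viehweg theorem \cite[\S1-2]{KMM} gives the vanishing.

For a non-zero limit of discrete series of $\U(p,q)$, we only know that $\lambda_i\geq\lambda_{i+1}$, with $\lambda_i-\lambda_{i+1}\geq1$ when $\eps_i=\eps_{i+1}$. We apply the same theorem with a boundary divisor. Put $c_i=i(N-i)/N^2$ if $\eps_i\neq\eps_{i+1}$, and $c_i=0$ otherwise, with $c_0=c_N=0$. For $c_i\neq0$, the equation $x_{i,i+1}=0$ defines a smooth divisor $D_i$, and these divisors have normal crossings. It suffices to check that
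$$
\eta=\lambda-\rho+2\rho_c+\sum_ic_i\alpha_i
$$
is strictly dominant for $K$, where the $\alpha_i$ are the simple roots of $G$. Indeed, $\Lcal_\eta$ is the class of $\Lcal_\Lambda\otimes\omega_Y^{-1}(-\sum c_iD_i)$.

Let $i<j$ be consecutive indices of the same sign, and put $m=j-i-1$. Then
$$
\eta_i-\eta_j=(\lambda_i-\lambda_j+1-m)+(c_i-c_{i-1})-(c_j-c_{j-1}).
$$
If $m=0$, this is at least $2-c_{i-1}-c_{i+1}>0$. If $m\geq1$, the first bracket is non-negative, because the $m$ intermediate indices all have the same sign. The remaining terms have a positive sum, because $c_i$ and $c_{j-1}$ are values of the strictly concave function $k(N-k)/N^2$, which bounds all the $c_k$. \qed

\subsection{Appendix B}

Let $W$ be a vector space with a complete flag $(F_i)$ and two subspaces $S,S'$. These data form a representation of a quiver of type $D$ with injective arrows. By Gabriel's theorem, $W$ has a compatible decomposition $W=\bigoplus W_a$, in which each $W_a$ is either a line, or a plane on which $S$, $S'$ and a member of the flag cut out three distinct lines. In particular, the stabilizer of the flag has finitely many orbits on pairs of subspaces.

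A {\em symmetric staircase} is a space $\Bcal$ of bilinear forms on $W$ defined by vanishing on $F_i\times F_j$, for $(i,j)$ in a given symmetric set of pairs. Let $L$ be the largest member of the flag such that all forms in $\Bcal$ vanish on $L\times L$. Let $\Bcal_{S,S'}$ be the subspace of forms vanishing on $S\times S'$, and put $R=S\cap S'$.

\begin{lem}\label{lem:trace}
The trace of the transposition on $Q=\Bcal/(\Bcal_{S,S'}+\Bcal_{S',S})$ is at least $\dim R-\dim(R\cap L)$. If $\Bcal$ consists of all forms, the trace equals $\dim R$.
\end{lem}

\begin{proof}
The decomposition of $W$ gives $\Bcal=\bigoplus\Bcal_{ab}$ and $Q=\bigoplus Q_{ab}$. The transposition exchanges $Q_{ab}$ and $Q_{ba}$, so only the $Q_{aa}$ contribute to the trace.

If $W_a$ is a line, then $Q_{aa}$ is non-zero exactly when $W_a\subset R$ and $W_a\not\subset L$. It then contributes $1$. The total contribution of the lines is $\dim R-\dim(R\cap L)$.

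Suppose that $W_a$ is a plane and that $\Bcal_{aa}\neq0$. Let $s$ and $s'$ span the lines cut out by $S$ and $S'$. The space $\Bcal_{aa}$ contains the square of a linear form whose kernel is the line of the flag. On this square, the functionals $\beta\mapsto\beta(s,s')$ and $\beta\mapsto\beta(s',s)$ take the same non-zero value. So either they are independent on $\Bcal_{aa}$, and then $Q_{aa}=0$, or they are equal, and then $Q_{aa}$ contributes $1$. When $\Bcal$ consists of all forms, they are independent and $L=0$.
\end{proof}

\end{document}
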